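\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\lo}{\phi^{\rm lo}}
\newcommand{\hi}{\phi^{\rm hi}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Growth of Sobolev norms for periodic KP-I]{Growth of Sobolev Norms for the Periodic Kadomtsev-Petviashvili I Equation}
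\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KP-I equation on an arbitrary rectangular torus, with data in $H^s$, $s>7/2$. We prove that every solution is bounded in $H^{s/2}$ uniformly in time, and that for a dense $G_\delta$ set of data the solution is unbounded in $H^\sigma$ for every $\sigma>s/2$. For these data the $H^s$ norm grows faster than linearly along a sequence of times.
\end{abstract}
\maketitle

\section{Introduction}
We study the KP-I initial value problem (IVP)
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
\partial_tu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u+6u\partial_xu=0,\\
u(x,y,0)=u_0(x,y),\qquad (x,y)\in\T_\gamma,\ t\in\R,
\end{array}\right.
\end{equation}
where $\T_\gamma=(\R/2\pi\Z)\times(\R/2\pi\gamma^{-1}\Z)$, $\gamma>0$, and $u$ is real with mean zero in $x$. The equation was derived in \cite{KP} for long waves that depend weakly on the transverse variable. After a rescaling, KP-I on any rectangular torus takes the form \eqref{ivp}.

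Most of the work on KP-I concerns the construction of global solutions. I\'orio and Nunes \cite{IN} obtained local well-posedness in $H^s$, $s>2$. Molinet, Saut and Tzvetkov showed that on $\R^2$, in contrast with KP-II \cite{B2}, Picard iteration fails in Sobolev spaces \cite{MST}, and they built global solutions from higher conservation laws \cite{MST1}. Colliander, Kenig and Staffilani \cite{CKS} (see also \cite{CIKS}) approached the energy space by using weights, and Ionescu, Kenig and Tataru \cite{IKT} reached it. Later improvements are in \cite{GM,Guo,KSS}. On the torus, Schwarz \cite{Sw} and Colliander \cite{C} derived global bounds from the first few conservation laws, Ionescu and Kenig \cite{IK} proved global well-posedness in the second energy space, and Zhang \cite{Zh} proved local well-posedness in a Besov version of the energy space.

Here we ask what these global solutions do for large times. For periodic KdV, every $H^s$ solution is almost periodic in $H^s$ (see \cite{KaP}). KP-I also has a Lax pair and infinitely many formal conservation laws. However, its resonances are known to obstruct the usual theory of integrable systems on a torus \cite{ZS,Kr}, and it has not been clear whether they can move energy to arbitrarily high frequencies. To describe the resonances, write a frequency as $(\xi,\eta)=(k_1-k_2,\,k_2^2-k_1^2)$. The dispersion relation becomes
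\[
\xi^3+3\eta^2/\xi=4(k_1^3-k_2^3),
\]
so the wave $(k_1,k_2)$ resonates with the pair $(k_1,k_3)$, $(k_3,k_2)$ for every $k_3$. In particular the frequency $(N,0)$ can decay into the two frequencies $(N/2,\pm N^2/4)$. The weight $|\xi|+|\eta/\xi|$ that appears in the conservation laws is equal to $N$ at all three, while the length of the frequency vector passes from $N$ to about $N^2/4$.

The existence of unbounded Sobolev orbits for dispersive equations on tori is a problem of Bourgain \cite{B3}. For the cubic Schr\"odinger equation, growth by an arbitrarily large finite factor was obtained in \cite{CKSTT,GK}. Unbounded orbits were found for modified nonlinearities \cite{H}, on product spaces \cite{HPTV}, and for generic data of the cubic Szeg\H o equation \cite{GG}. Very recently Chen \cite{Ch1,Ch2} has announced them for the cubic half-wave and Schr\"odinger equations on tori. To our knowledge none were known for KP-I. Our goal is to determine exactly which Sobolev norms of a generic solution of \eqref{ivp} remain bounded.

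\begin{definition}
For $\zeta=(\xi,\eta)\in\Z\times\gamma\Z$ let $e_\zeta=e^{i(\xi x+\eta y)}$, $\la\xi\ra=\max(1,|\xi|)$ and
\[
w(\zeta)=\la\xi\ra+|\eta|/\la\xi\ra .
\]
We denote by $H^s$ and $E^s$ the spaces of real functions $u=\sum_{\xi\ne0}\hat u(\zeta)e_\zeta$ with norms $\||\zeta|^s\hat u\|_{\ell^2}$ and $\|w^s\hat u\|_{\ell^2}$ respectively.
\end{definition}

Thus $E^1$ is the energy space, and $H^s\subset E^s\subset H^{s/2}$ for $s\ge0$. We first show that every $E^s$ norm with $s\geq2$ is controlled.

\begin{theorem}\label{bounded}
Let $\gamma>0$ and $s\ge2$. Smooth solutions of \eqref{ivp} are global and satisfy
\begin{equation}\label{unif}
\sup_{t\in\R}\|u(t)\|_{E^s}\le C(s,\gamma,\|u_0\|_{E^s}).
\end{equation}
If $s>7/2$, then \eqref{ivp} is globally well-posed in $H^s$ and \eqref{unif} holds for all $u_0\in H^s$. In particular every such solution is bounded in $H^{s/2}$.
\end{theorem}

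Our main result says that this loss of half of the derivatives does occur, on every torus and for generic data.

\begin{theorem}\label{generic}
Let $\gamma>0$ and $s>7/2$. There is a dense $G_\delta$ set of data $u_0\in H^s$ for which the solution of \eqref{ivp} satisfies
\[
\limsup_{t\to\pm\infty}\frac{\|u(t)\|_{H^\sigma}}{|t|^{\alpha}}=\infty
\qquad\text{whenever}\quad \frac s2<\sigma\le s,\quad 0\le\alpha<\frac{2\sigma-s}{s-1}.
\]
\end{theorem}

Theorem \ref{generic} follows from a quantitative instability which holds near arbitrary data.

\begin{theorem}\label{instab}
Let $\gamma>0$, $s\ge2$, $0<\eps<1$, and let $U\neq0$ be a real trigonometric polynomial with mean zero in $x$. There is $C>0$ such that for every large prime $N$ there are a smooth solution $v$ of \eqref{ivp} and a time $t_*$ with $C^{-1}\le t_*/(N^{s-1}\log N)\le C$ and
\[
\|v(0)-U\|_{H^s}\le C_{s,\gamma}\,\eps,\qquad
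\|v(t_*)\|_{H^\sigma}\ge C^{-1}N^{2\sigma-s}\quad(0\le\sigma\le s).
\]
\end{theorem}

\begin{remark}
By Theorem \ref{bounded}, a smooth solution has a relatively compact orbit in $C^\infty$. By Theorem \ref{generic}, a generic $H^s$ solution is not even bounded in $H^s$. Hence, unlike for KdV, no homeomorphism of $H^s$ conjugates the flow to one whose orbits are almost periodic.
\end{remark}

\begin{remark}
The condition $s>7/2$ is used only to have a global flow on $H^s$. The threshold $\sigma=s/2$ is optimal, but we do not prove that the range of $\alpha$ is.
\end{remark}

Let us explain the proof of Theorem \ref{instab}. We add to $U$ a wave of frequency about $N$ and amplitude $\eps N^{-s}$. It needs a time of order $N^{s-1}\log N$ to decay, and we know almost nothing about the evolution of $U$ over such times. We therefore never approximate the solution. Instead we adjust the data so that the Lax operator has an exact double eigenvalue at a complex quasimomentum, with one eigenfunction of low frequency and one of high frequency. The maximum principle in the quasimomentum shows that these two eigenfunctions grow at very different rates. A Darboux transformation built from a combination of them is then an exact solution which starts close to $U$ and displays the decay at a later time.

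Several ingredients have a history. The linear instability of small periodic KP-I waves is proved in \cite{Ha}, and the Floquet theory of the Lax operator is studied in \cite{Kr}. Darboux transformations for KP are classical \cite{MS}, and the use of complex double points to produce homoclinic orbits goes back to \cite{EFM}. Baire's theorem was used to obtain unbounded orbits in \cite{H,GG}. The proof of Theorem \ref{bounded} combines the Riccati generating function for the conservation laws (see \cite{MST2}) with the integration over imaginary spectral parameters of \cite{KVZ,KT}.

We give $\T_\gamma$ measure one, and $\|\cdot\|$, $\la\cdot,\cdot\ra$ refer to $L^2(\T_\gamma)$. The mean in $x$ is denoted $[\,\cdot\,]_x$. We identify a function with its sequence of Fourier coefficients, so that a function of $\zeta$ acts as a Fourier multiplier. The norm $\|\cdot\|_{H^r}$ is also used for complex functions with no condition on the mean. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$.

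Section 2 contains estimates for the eigenfunctions of the Lax operator. Section 3 contains the multilinear estimates behind \eqref{unif}. The double eigenvalue is constructed in Section 4, and the growth of its eigenfunctions is estimated in Section 5. The three theorems are proved in Section 6.

\section{The Linear Estimates}

For $u$ smooth, real and of mean zero in $x$, and for $k\in\C$, let
\begin{align*}
L_k&=i\partial_y+\partial_x^2+2ik\partial_x+u,\\
B_k&=-4(\partial_x+ik)^3-6u(\partial_x+ik)-3u_x+3i\partial_x^{-1}u_y.
\end{align*}
A direct computation shows that \eqref{ivp} is equivalent to $\partial_tL_k=[B_k,L_k]$. We have $L_k^*=L_{\bar k}$ and $B_k^*=-B_{\bar k}$. For $\mu\in\C$,
\[
\mu-L_k=P-u,\qquad P(\zeta)=\mu+2k\xi+\xi^2+\eta .
\]
If $\Im k\ne0$, then $1+|P|\sim1+|\xi|+|\xi^2+\eta|\gtrsim|\zeta|^{1/2}$, with constants depending on $k$ and $\mu$. So the domain of $L_k$ does not depend on $k$, the operator $\mu-L_k$ is Fredholm of index zero, and its kernel consists of smooth functions. Since $u$ is real,
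\begin{equation}\label{impart}
\Im\la(P-u)\phi,\phi\ra=\sum_\zeta(\Im\mu+2\xi\Im k)|\hat\phi(\zeta)|^2 .
\end{equation}
If $\phi_t=B_k\phi$ and $D=\Re k-i\partial_x$, then
\begin{equation}\label{rate}
\frac{d}{dt}\log\|\phi\|=-\Im k\left(\frac{12\|D\phi\|^2-6\la u\phi,\phi\ra}{\|\phi\|^2}-4(\Im k)^2\right).
\end{equation}

\begin{lemma}[transport of eigenfunctions]\label{transport}
Let $u$ be a smooth solution of \eqref{ivp} on an interval containing $0$.

{\rm(a)} The equation $\phi_t=B_k\phi$ is well-posed in every Sobolev space, forward in time if $\Im k>0$ and backward if $\Im k<0$. Its propagator is holomorphic in $k$. If $\phi$ is a solution, so is $(\mu-L_k)\phi$.

{\rm(b)} If $\Im k\neq0$, every $\phi(0)\in\ker(\mu-L_k(0))$ extends to a unique smooth solution of $\phi_t=B_k\phi$ on the whole interval with $\phi(t)\in\ker(\mu-L_k(t))$. The map $\phi(0)\mapsto\phi(t)$ is an isomorphism between these kernels. If $\mu$ and $\phi(0)$ are holomorphic in $k$, so is $\phi(t)$.
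\end{lemma}

\begin{proof}
For $\Im k>0$, $B_k$ is the sum of a Fourier multiplier whose real part is bounded above and a first order operator with real leading coefficient. The energy method, applied to Galerkin approximations, gives the first two assertions of (a). The third is the Lax equation. The case $\Im k<0$ is symmetric.

In the well-posed direction the propagator maps one kernel into the other. On the kernels $\|D\phi\|\lesssim\|\phi\|$, locally uniformly in time, so this map is injective by \eqref{rate}. The same holds for the adjoint $\bar\mu-L_{\bar k}$ in the opposite direction of time. As the index is zero, the dimension of the kernel is constant, and the propagator is an isomorphism between kernels. In the ill-posed direction we define $\phi(t)$ by inverting it.

In that direction, let $\Phi_k$ be the propagator from time $t$ to time $0$. The operator $\phi\mapsto((\mu-L_k(t))\phi,\Phi_k\phi)$ is holomorphic in $k$, injective, and has closed range. So it has, locally, a holomorphic left inverse. Applying this inverse to $(0,\phi(0))$ gives $\phi(t)$.
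\end{proof}

In the rest of this section $k=\theta-i\kappa$ with $\theta\in\R$ and $0<\kappa\le1$. Put $m=\max(1,|\Re P|)$ and $\|f\|_X=\|m^{3/8}f\|$. We use Bourgain's estimate \cite{B1}
\begin{equation}\label{L4}
\|f\|_{L^4}\lesssim\|f\|_X .
\end{equation}
It holds uniformly in $k$ and $\mu$. Indeed, for fixed $\zeta$ and $1\le m_1\le m_2$, there are $O(m_1m_2^{1/2})$ points $\zeta'$ with $m(\zeta')\le m_1$ and $m(\zeta-\zeta')\le m_2$, and \eqref{L4} follows by Cauchy-Schwarz and dyadic summation. We also use the elementary inequality
\begin{equation}\label{subm}
w(\zeta+\zeta')\le2w(\zeta)w(\zeta').
\end{equation}

The next estimate is the only information about $u(t)$, $t>0$, that enters the proof of Theorem \ref{instab}.

\begin{proposition}[frequency localization]\label{static}
Let $s\ge2$, $\|u\|_{E^s}\le R$, $|\Im\mu|\le\kappa$ and $(P-u)\phi=0$. Put $K=1+|\theta|+\kappa^{-1/(s+1)}$. Then, with constants depending only on $s,\gamma,R$,
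\begin{gather}
\|\la\xi\ra^2\phi\|\lesssim K^2\|\phi\|,\qquad\|m\phi\|\lesssim(1+\kappa K)\|\phi\|,\label{st1}\\
\sup_y\big|[|\phi|^2]_x-\|\phi\|^2\big|\lesssim\kappa K\|\phi\|^2.\label{st2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Lambda$ be a large constant, $\cR=\{m\le\Lambda\}$ and $G=1_{\cR^c}/P$. Let $W$ be the function with Fourier coefficients $(2w)^s|\hat u|$, so that $\|W\|\lesssim R$. By \eqref{L4}, multiplication by $W$ maps $X$ to its dual. Hence the norm of $|G|W$ on $X$ is $O(R\Lambda^{-1/4})$, and we fix $\Lambda$ so that it is small. For $g$ supported in $\cR$ define
\[
\cX g=\sum_{j\ge0}(Gu)^jg,\qquad\cV g=1_\cR\,u\,\cX g .
\]
Then $\cX g=g$ on $\cR$, and $(P-u)\cX g=(P-\cV)g$. With $\phi_\cR=1_\cR\phi$ we have $\phi=\cX\phi_\cR$ and $(P-\cV)\phi_\cR=0$.

By \eqref{subm}, weights can be distributed among the factors $u$ in these series, which are then dominated by the series in $|G|W$. This has two consequences. First, $w(\zeta-\zeta')^s|\cV(\zeta,\zeta')|$ is the kernel of a bounded operator on $\ell^2(\cR)$. Second, since $\cX g-g$ is supported where $m>\Lambda$,
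\begin{equation}\label{ext}
\|\la\xi\ra^a(\cX g-g)\|\le\tfrac13\|\la\xi\ra^ag\|,\qquad0\le a\le2 .
\end{equation}

Let $K'\ge2|\theta|+2\Lambda$, $g=1_{\xi>K'}\phi_\cR$ and $h=\cX g$. Then
\[
\la(P-u)h,h\ra=\la(P-\cV)g,g\ra=\la\cV(\phi_\cR-g),g\ra .
\]
If $\zeta,\zeta'\in\cR$ and $\xi>K'\ge\xi'$, then $|\eta-\eta'|\ge|\xi-\xi'||2\theta+\xi+\xi'|-2\Lambda$, and so
\[
w(\zeta-\zeta')\ge|\xi-\xi'|+|2\theta+\xi+\xi'|-2\Lambda\ge2|\theta+\xi|-2\Lambda\ge K'.
\]
The right side of the identity above is therefore $O(K'^{-s}\|\phi\|\|g\|)$. By \eqref{impart} and \eqref{ext}, the imaginary part of the left side has modulus at least
\[
\kappa\|\la\xi\ra^{1/2}g\|^2-3\kappa\|\la\xi\ra^{1/2}(h-g)\|^2\ge\tfrac12\kappa K'\|g\|^2 .
\]
The region $\xi<-K'$ is treated in the same way, and we obtain
\[
\|1_{|\xi|>K'}\phi_\cR\|\lesssim\kappa^{-1}K'^{-s-1}\|\phi\|.
\]
Summing over dyadic $K'\gtrsim K$ and using \eqref{ext} gives the first bound in \eqref{st1}. The second follows from $P\phi=u\phi$, $|\Im P|\le3\kappa\la\xi\ra$ and $\|u\|_{L^\infty}\lesssim R$. Finally, the equation gives $|\partial_y[|\phi|^2]_x|\lesssim\kappa[|\phi|^2+|\phi||\phi_x|]_x$, and integration in $y$ gives \eqref{st2}.
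\end{proof}

We close the section with the binary Darboux transformation \cite{MS}, which we verify in our normalization.

\begin{lemma}[Darboux transformation]\label{darboux}
Let $u$ be a smooth solution of \eqref{ivp} and let $\phi(t)$ be as in Lemma \ref{transport}{\rm(b)}. Put
\[
F(x,y,t)=\int_0^\infty e^{-2\kappa r}|\phi(x-r,y,t)|^2dr .
\]
If $F>0$ everywhere, then $v=u+2\partial_x^2\log F$ is a smooth solution of \eqref{ivp}, and
\begin{equation}\label{incr}
\partial_x^{-1}(v-u)=2|\phi|^2/F-4\kappa .
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi=e^{ikx+i(\mu-k^2)y}\phi$ on $\R^2$ satisfies $L_0\psi=0$ and $\psi_t=B_0\psi$. Let $\rho=|\psi|^2$, $j=\Im(\bar\psi\psi_x)$ and $\tau=\int_{-\infty}^x\rho$. Then $\tau=e^{2\kappa x+cy}F$ for a real constant $c$, and the two equations for $\psi$ give
\begin{gather*}
\tau_x=\rho,\qquad\tau_y=-2j,\qquad\tau_t=-4\rho_{xx}+12|\psi_x|^2-6u\rho,\\
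j_y=(\tfrac12\rho_{xx}-2|\psi_x|^2)_x+u_x\rho,\qquad\rho|\psi_x|^2=\tfrac14\rho_x^2+j^2 .
\end{gather*}
It follows that
\[
\tau_{xt}+\tau_{xxxx}+6u\tau_{xx}-3\tau_{yy}=0,\qquad
\tau_x\tau_t+4\tau_x\tau_{xxx}-3\tau_{xx}^2+6u\tau_x^2-3\tau_y^2=0 .
\]
Hence $l=\log\tau$ satisfies $l_{xt}+l_{xxxx}+6l_{xx}^2+6ul_{xx}-3l_{yy}=0$. Applying $2\partial_x^2$ shows that $v=u+2l_{xx}$ satisfies the $x$ derivative of the equation in \eqref{ivp}. Since $v$ is periodic with mean zero in $x$, it satisfies the equation itself. The identity \eqref{incr} follows from $F_x=|\phi|^2-2\kappa F$.
\end{proof}

\section{The Multilinear Estimates}

There are $O(R^3)$ frequencies with $w\le R$. Thus $\|\hat u\|_{\ell^1}\lesssim\|u\|_{E^r}$ for $r>3/2$, and $\|\nabla u\|_{L^\infty}\lesssim\|u\|_{E^r}$ for $r>7/2$. In the same way, the inequalities of Young and H\"older give, for $p\ge3$ and $\delta>0$,
\begin{equation}\label{young}
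\sum_{\zeta_1+\dots+\zeta_p=0}\ \prod_{j=1}^pw(\zeta_j)^r|\hat u(\zeta_j)|\lesssim\|u\|^p_{E^{r+3/2-3/p+\delta}} .
\end{equation}
Smooth solutions conserve $\|u\|$ and $\int u_x^2+3(\partial_x^{-1}u_y)^2-2u^3$. By \eqref{young} and interpolation, the cubic term is $O(\|u\|^{3/2-3\delta}\|u\|_{E^1}^{3/2+3\delta})$. So \eqref{unif} holds for $s=1$.

\begin{proposition}\label{apriori}
Let $s\ge2$ and let $u$ be a smooth solution of \eqref{ivp} on a compact interval $I\ni0$. Then $\sup_I\|u(t)\|_{E^s}\le C(s,\gamma,\|u_0\|_{E^s})$.
\end{proposition}

\begin{proof}
Let $a=\sup_I\|\hat u(t)\|_{\ell^1}$ and $\kappa_0=C(1+a)^{1/2}$, with $C$ large.

\smallskip\noindent{\bf Step 1: a conserved eigenvalue.}
The multiplier $R_k=i(2k+\xi+\eta/\xi)^{-1}1_{\xi\neq0}$ is bounded by $(2|\Im k|)^{-1}$. So for $|\Im k|\ge\kappa_0$ the equation
\[
q=R_k(u+q^2)
\]
can be solved by iteration in the Wiener algebra, and $\mu(k)=\int q^2$ is holomorphic in $k$. Let $h=\partial_x^{-1}q+h_0(y)$, where $h_0$ is periodic and $ih_0'=\mu(k)-[q^2]_x$. Then
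\[
ih_y+h_{xx}+2ikh_x+h_x^2+u=\mu(k),
\]
that is, $L_ke^h=\mu(k)e^h$. If $|\Im k|>a$, then $i\Im k$ is in the resolvent set of $L_k$, so the spectrum is discrete. It does not depend on $t$, by Lemma \ref{transport}. As $\mu(k)$ is continuous in $t$, it is conserved. By analytic continuation this holds for all $|\Im k|\ge\kappa_0$.

The iteration gives $\mu=\sum_{p\ge2}\mu_p$. Here $\mu_p$ is a sum of at most $4^p$ terms, indexed by binary trees, of the form
\begin{equation}\label{tree}
\sum_{\zeta_1+\dots+\zeta_p=0}\ \prod_{j=1}^p\hat u(\zeta_j)\prod_{e=1}^{2p-2}R_k(\sigma_e),\qquad\sigma_e=\sum_{j\in S_e}\zeta_j,
\end{equation}
where each $S_e$ is a nonempty proper subset of $\{1,\dots,p\}$.

Let $j_0=\lfloor s\rfloor+1$, $(\mathsf Sf)(\kappa)=f(2\kappa)$ and $\Delta=\prod_{j=1}^{j_0}(1-4^j\mathsf S)$. The operator $\Delta$ annihilates $\kappa^{-2},\kappa^{-4},\dots,\kappa^{-2j_0}$. Define
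\[
I_p=\int_{\kappa_0}^\infty\kappa^{2s+1}\Delta\big(\mu_p(i\kappa)+\mu_p(-i\kappa)\big)\,d\kappa .
\]
The estimates below show that everything converges absolutely, so $\sum_pI_p$ is conserved.

\smallskip\noindent{\bf Step 2: the quadratic term.}
With $r_\pm=-\eta/(2\xi)\pm\xi/2$,
\[
\mu_2(k)=-\frac14\sum_\zeta\frac{|\hat u(\zeta)|^2}{(k-r_+)(k-r_-)} .
\]
The factor $(k-r_+)^{-1}(k-r_-)^{-1}$ is the mean of $(k-r)^{-2}$ over $r$ between $r_-$ and $r_+$. Moreover
\[
\int_0^\infty\kappa^{2s+1}\Delta\frac{r^2-\kappa^2}{(r^2+\kappa^2)^2}\,d\kappa=c_s|r|^{2s},\qquad
c_s=\frac{(2s+1)\pi}{2\sin\pi s}\prod_{j=1}^{j_0}(1-4^{j-1-s}).
\]
To see this, keep $j_0$ fixed, integrate by parts when $-1<s<0$, and continue analytically to $s<j_0$. At integer $s$ a simple zero of the product cancels the pole, so $c_s\neq0$ in all cases. The mean of $|r|^{2s}$ between $r_-$ and $r_+$ is comparable to $w(\zeta)^{2s}$. The range $\kappa<\kappa_0$ contributes $O(\kappa_0^{2s})$. Hence, up to an error $O(\kappa_0^{2s}\|u\|^2)$, the quantity $-I_2/c_s$ is comparable to $\|u\|_{E^s}^2$.

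\smallskip\noindent{\bf Step 3: the higher terms.}
We consider two cases.

\noindent{\bf Case A:} $p>s+2$. By Young's inequality, $|\mu_p(\pm i\kappa)|\le4^p\|u\|^2a^{p-2}(2\kappa)^{2-2p}$. The sum of $|I_p|$ over these $p$ is $O(\kappa_0^{2s}\|u\|^2)$.

\noindent{\bf Case B:} $3\le p\le s+2$. Fix a term of \eqref{tree}, and let $\Psi(k)=\prod_eR_k(\sigma_e)$ and $w_*=\max_ew(\sigma_e)$. For $\kappa\ge w_*$, the function $\Psi(i\kappa)+\Psi(-i\kappa)$ is a convergent series in even powers of $1/\kappa$. Therefore
\[
\big|\Delta\big(\Psi(i\kappa)+\Psi(-i\kappa)\big)\big|\lesssim\kappa^{2-2p}\min(1,w_*/\kappa)^{2j_0+4-2p}.
\]
The integral of this against $\kappa^{2s+1}d\kappa$ over $\kappa\ge1$ is $O(w_*^{2s+4-2p+2\delta})$. Since $\sigma_e$ also equals $-\sum_{j\notin S_e}\zeta_j$, \eqref{subm} gives $w_*^2\lesssim\prod_jw(\zeta_j)$. By \eqref{young}, $|I_p|\lesssim\|u\|^p_{E^{s+7/2-p-3/p+2\delta}}$. Thus, for small $\delta$,
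\[
|I_3|\lesssim\|u\|^3_{E^{s-1/2+2\delta}},\qquad|I_p|\lesssim\|u\|^p_{E^{s-1}}\quad(4\le p\le s+2).
\]

\smallskip\noindent{\bf Step 4: induction.}
Let $Y=1+\sup_I\|u\|_{E^s}$. If $s=2$, the bound in $E^1$ and interpolation give $a\lesssim Y^{1/2+\delta}$, so $\kappa_0^{2s}\lesssim Y^{1+2\delta}$. If $s>2$, we may assume by induction that $u$ is bounded in $E^{\max(2,s-1)}$, and then $\kappa_0\lesssim1$. In both cases $u$ is bounded in $E^{s-1}$, so $|I_3|\lesssim Y^{3/2+6\delta}$. The conservation of $\sum_pI_p$ yields $Y^2\lesssim Y^{3/2+6\delta}$, with a constant depending only on $s$, $\gamma$ and $\|u_0\|_{E^s}$.
\end{proof}

\section{The Double Eigenvalue}

From now on $s,\gamma,\eps,U$ are as in Theorem \ref{instab}, and $M\ge4s+20$ is an integer, to be chosen in Section 6 in terms of $s$. Implicit constants may depend on these five quantities, but not on the large prime $N$. The notation $o(1)$ refers to $N\to\infty$. Put
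\[
n=N^{1/3},\qquad A=\eps N^{-s},\qquad\cD=\{z\in\C:\ |z|\le N^{1/10},\ \Im z\le-N^{-1/10}\}.
\]

\begin{proposition}\label{node}
There are a real trigonometric polynomial $u_0$ of degree $O(N^2)$, with mean zero in $x$ and $\|u_0-U\|_{H^s}\le C_{s,\gamma}\eps$, a real number $k^0=n+O(1)$, and a point $z_*=-3i/5+o(1)$ with the following properties. Here $L_k$ has potential $u_0$, and $k(z)=k^0+Az/N$.

{\rm(i)} There are holomorphic functions $\mu(z)$, $\lo(z)$ on $\cD$ with
\[
L_{k(z)}\lo=\mu\lo,\quad|\mu|\le1,\quad|\Im\mu|\le|\Im k|,\quad\|\lo\|=1+O(1/n).
\]
Moreover $\|\lo(z_*)-f\|\lesssim N^{s+2-M}$, where $\|f-1\|_{L^\infty}=o(1)$ and $\|f\|_{H^r}\lesssim_r1+N^{r-s}$ for all $r\ge0$.

{\rm(ii)} $L_{k(z_*)}$ has a second eigenfunction $\hi$ with eigenvalue $\mu(z_*)$, independent of $\lo(z_*)$, with $\|\hi\|\sim1$.

{\rm(iii)} On the disc $\cD'=\{|z-\bar z_*|\le1/5\}$ there are holomorphic functions $\mu'(z)$, $g(z)$, with $g(z)$ smooth on $\T_\gamma$, such that
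\[
\|g\|\sim1,\qquad\|(\mu'-L_{k(z)})g\|\lesssim N^{-M},\qquad|\la\hi,g(\bar z_*)\ra|\gtrsim1 .
\]
Moreover $|\Im\mu'|\ge A/10$ on an arc of $\partial\cD'$ whose length is an absolute constant.
\end{proposition}

We start by choosing the resonant frequencies. Let $\xi_1=\lfloor N/2-n\rfloor$. Since $N$ is prime, the numbers $\eta_0\xi_1/N-\eta_1$ with $\eta_0\in\gamma\Z\cap[0,\gamma N)$ and $\eta_1\in\gamma\Z$ fill $(\gamma/N)\Z$. We choose $\eta_0,\eta_1$ so that
\begin{equation}\label{arith}
\frac{\eta_0\xi_1}N-\eta_1-\xi_1(N-\xi_1)=-\frac{\|U\|^2}{4n^2}+O(1/N).
\end{equation}
Then $\eta_1=-N^2/4+O(N)$. Set
\[
\zeta_0=(N,\eta_0),\quad\zeta_1=(\xi_1,\eta_1),\quad\zeta_2=\zeta_1-\zeta_0,\quad\zeta_3=0,
\]
and write $\zeta_a=(\xi_a,\eta_a)$, $e_a=e_{\zeta_a}$ and $p_a=P(\zeta_a)$ for $a=1,2,3$. For $\lambda\in[1/2,3/2]$ let
\[
u^0=\lambda U+V,\qquad V=A(e_{\zeta_0}+e_{-\zeta_0}).
\]
Let $Q$ be the projection that removes the frequencies $\zeta_1,\zeta_2,\zeta_3$. We call a set $\{\xi=\text{const}\}$ a column. Note that multiplication by $U$ always changes the column.

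We have $p_3=\mu$ and $p_1-p_2=N(2k+2\xi_1-N)+\eta_0$. So $(p_1,p_2)$ are affine coordinates for $(k,\mu)$, and $k=n+O(1)$ when they are bounded. For $a=1,2$ we put $n_a=N$ and work in the region $|p_1|,|p_2|\le\gamma/2$. For $a=3$ we put $n_3=n$ and work in the region $|\mu|\le\gamma/2$, $|k-n|\le C$, with $C$ a large constant. In these regions
\begin{equation}\label{near}
P(\zeta_a+\zeta)=p_a+\xi(2k+2\xi_a+\xi)+\eta,
\end{equation}
and $2k+2\xi_a$ equals $N$, $-N$, $2n$ for $a=1,2,3$ respectively, up to $O(1)$.

Consider a frequency, other than $\zeta_1,\zeta_2,\zeta_3$, that is reached from $\zeta_a$ by a bounded number of steps in the Fourier support of $u^0$. By \eqref{near}, $|P|\ge\gamma/2$ there, and $|P|\gtrsim n_a$ unless it lies in one of the columns $\xi=\xi_b$. With $G=Q/P$ and $J=12M$, we may therefore define
\[
f_a=\sum_{j=0}^J(Gu^0)^je_a,\qquad
\cM^0_{ab}=p_a\delta_{ab}-\sum_{j=0}^J\la u^0(Gu^0)^je_b,e_a\ra .
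\]
A $V$ step gains a factor $A\le N^{-2}$. Hence the first step in $(Gu^0)^je_a$, and at least one of any two consecutive steps, gains a factor $O(1/n_a)$. It follows that
\begin{equation}\label{quasi}
\|\hat f_a-\hat e_a\|_{\ell^1}\lesssim1/n_a,\qquad
(P-u^0)f_b=\sum_a\cM^0_{ab}e_a+O_{L^2}(N^{-2M}).
\end{equation}
No path of bounded length joins $\zeta_3$ to $\zeta_1$ or $\zeta_2$. So $\cM^0$ consists of a $2\times2$ block $H$ and the scalar $\ell=\cM^0_{33}$. Both are holomorphic in $(k,\mu)$ and Hermitian for real $(k,\mu)$, and
\begin{equation}\label{entries}
H_{aa}=p_a+O(1/N),\qquad H_{12},H_{21}=-A+O(A/N),\qquad\ell=\mu+O(1/n).
\end{equation}

\begin{lemma}[tuning]\label{tuning}
There are $\lambda=1+O(1/n)$ and real numbers $k^0=n+O(1)$, $\mu^0=O(n^{-2})$ such that, in the coordinates $k=k^0+Az/N$, $\mu=\mu^0+A\nu$, and for $|z|,|\nu|\le2N^{1/10}$,
\begin{gather}
H=A\begin{pmatrix}\nu+z&-1\\-1&\nu-z\end{pmatrix}+O\big(AN^{-2/3}(1+|z|+|\nu|)\big),\label{Hform}\\
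\ell=A(\nu-\nu_3(z))(1+O(1/n)).\label{lform}
\end{gather}
Here $\nu_3$ is holomorphic and real on the real axis, $\nu_3(0)=4/5$, and $\nu_3'=O(n^{-1}N^{-1})$.
\end{lemma}

\begin{proof}
By \eqref{entries} and Cauchy's estimates, $\ell=(\mu-\mu_3(k))(1+O(1/n))$, where $\mu_3$ is holomorphic, real for real $k$, and $\mu_3,\mu_3'=O(1/n)$. We claim that
\begin{equation}\label{mu3}
\mu_3(k)=-\frac{\lambda^2\|U\|^2}{4k^2}+O(n^{-3}).
\end{equation}
In the sum defining $\ell$, the paths that contain a $V$ step, or at least three intermediate frequencies outside the column $\xi=0$, contribute $O(n^{-3})$. In the remaining paths we use, for $\xi\ne0$ and $\mu=O(1/n)$,
\[
\frac1{P(\zeta)}=\frac1{2k\xi}-\frac{\xi^2+\eta}{4k^2\xi^2}+O(n^{-3}).
\]
The paths with two steps give the main term of \eqref{mu3}, since the terms odd in $\zeta$ cancel. What is left are the paths with three steps, and the paths with four steps that return to $\xi=0$ halfway. Their terms of order $k^{-2}$ vanish because $[U(\partial_x^{-1}U)^2]_x=0$ and $[U\partial_x^{-1}U]_x=0$ respectively. This proves \eqref{mu3}.

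By \eqref{entries} and the contraction principle, the equations $H_{11}=H_{22}=0$ have a unique solution $(p_1,p_2)=O(1/N)$. It is real and continuous in $\lambda$. Let $(k^0,\mu^0)$ be the corresponding point. Then $2k^0=N-2\xi_1-\eta_0/N+O(N^{-2})$, and by \eqref{arith}
\[
\mu^0=p_1-2k^0\xi_1-\xi_1^2-\eta_1=-\frac{\|U\|^2}{4n^2}+O(1/N).
\]
Since $N=n^3$, we get $\mu_3(k^0)-\mu^0=(1-\lambda^2)\|U\|^2/(4n^2)+O(n^{-3})$. By the intermediate value theorem this equals $4A/5$ for some $\lambda=1+O(1/n)$. We obtain \eqref{lform} with $\nu_3=(\mu_3(k)-\mu^0)/A$.

Finally, the increment of $p_a$ from the point $(k^0,\mu^0)$ is $A(\nu+2\xi_az/N)$, and $2\xi_a/N=\pm1+O(N^{-2/3})$. So \eqref{Hform} follows from \eqref{entries} and Cauchy's estimates.
\end{proof}

We fix this $\lambda$, and work on the tube
\[
\cT=\{(z,\nu):\ z\in\cD,\ |\nu-\nu_3(z)|\le N^{-2}\}.
\]
There $k=\theta-i\kappa$, and
\begin{equation}\label{tube}
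\theta=n+O(1),\qquad\kappa\ge AN^{-11/10},\qquad|\Im\mu|\le\kappa,\qquad p_a=o(1).
\end{equation}
The next lemma shows that the remaining frequencies do not interfere. It needs no Diophantine condition, because the imaginary part of $P$ separates the columns.

\begin{lemma}[resolvent estimate]\label{resolvent}
On $\cT$ the operator $Q(P-u^0)Q$ is invertible on $QL^2$, and its inverse has norm $O(1/\kappa)=O(N^{s+2})$.
\end{lemma}

\begin{proof}
The index is zero, so it suffices to prove $\|\phi\|\lesssim\kappa^{-1}\|f\|$ when $\phi=Q\phi$ has finite Fourier support and $f=Q(P-u^0)\phi$. Put $\|\phi\|_*=\|\la\xi\ra^{1/2}\phi\|$. Clearly $\|P\phi\|\lesssim\|\phi\|+\|f\|$. We also have
\begin{equation}\label{column}
\|1_{\xi=\xi_a}\phi\|\lesssim n_a^{-1}\|\phi\|+\|f\|,\qquad a=1,2,3 .
\end{equation}
Indeed, in this column $|P|\gtrsim n_a$ where $|\eta-\eta_a|\ge n_a/2$. At its other points, except $\zeta_a$, we have $|P|\ge\gamma/2$. By \eqref{near}, all the frequencies coupled to those points by $U$ satisfy $|P|\gtrsim n_a$, and $V$ contributes only $O(A\|\phi\|)$.

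Let $\Omega=\{\xi>-\theta,\ \eta<-\theta\}$, and let $\chi=1$ on $\Omega$ and $\chi=-1$ elsewhere. The imaginary part of $\la f,\chi\phi\ra$ gives
\begin{equation}\label{flux}
\kappa\|\phi\|_*^2\lesssim\|f\|\|\phi\|+\kappa\sum_{\chi\xi\le0}\la\xi\ra|\hat\phi|^2+|\la[\chi,U]\phi,\phi\ra|+|\la V\phi,\chi\phi\ra| .
\end{equation}
We show that each of the last three terms is at most $o(\kappa)\|\phi\|_*^2+O(\|f\|^2)$, which proves the lemma. Recall that $\Re P=\eta+\xi(2\theta+\xi)+o(1)$.

\smallskip\noindent{\bf The sum over $\chi\xi\le0$.}
If $\zeta\in\Omega$ and $\xi<0$, then $|\xi|<\theta$ and $\Re P\le-\theta+1$. If $\zeta\notin\Omega$ and $\xi>0$, then $\Re P\ge\theta\xi$. In both cases $n\la\xi\ra\lesssim|P|^2$. Using \eqref{column} for $\xi=0$, we find that the sum is $O(n^{-1}\|\phi\|^2+\|f\|^2)$.

\smallskip\noindent{\bf The term with $U$.}
It involves only frequencies within distance $O(1)$ of $\partial\Omega$. Within any fixed distance of $\partial\Omega$ we have $|P|\gtrsim n$. In fact, if $\xi\ge1$ there, then $\eta=-\theta+O(1)$ and $\Re P\ge\theta-O(1)$. If $\xi\le0$, then $\xi\ge-2\theta$ and $\Re P\le-\theta+O(1)$. We iterate the equation $\phi=P^{-1}(\lambda U\phi+V\phi+f)$ on neighborhoods of $\partial\Omega$ a fixed number $j>3s$ of times. This bounds the norm of $\phi$ near $\partial\Omega$ by $O(A\|\phi\|+\|f\|)$. The term is thus $O(A^2\|\phi\|^2+\|f\|^2)$, and $A^2=o(\kappa)$.

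\smallskip\noindent{\bf The term with $V$.}
It is at most $2A\sum_\zeta|\hat\phi(\zeta)||\hat\phi(\zeta-\zeta_0)|$. By \eqref{column}, the column $\xi=\xi_1$ contributes $O(AN^{-2}\|\phi\|^2+\|f\|^2)$. For $\xi\neq\xi_1$ we have
\[
P(\zeta)-P(\zeta-\zeta_0)=2N(\xi-\xi_1)+o(1),\qquad
|\xi-\xi_1|^2\min(\la\xi\ra,\la\xi-N\ra)\gtrsim N .
\]
So one of the two frequencies has $|P|\gtrsim N|\xi-\xi_1|$, and these terms contribute $O(AN^{-3/2}\|P\phi\|\|\phi\|_*)$. By \eqref{tube}, $AN^{-3/2}=o(\kappa)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{node}]
We take
\[
u_0=u^0+Z,\qquad Z=2\Re(b_1e_1+b_2e_2),\qquad b\in\C^2,\ |b|\le N^{-M}.
\]
Then $\|u_0-U\|_{H^s}\le C_{s,\gamma}\eps$ for large $N$, and Lemma \ref{resolvent} remains true for $u_0$.

\smallskip\noindent{\bf Step 1: exact reduction.}
On $\cT$ let $\tilde f_a\in e_a+QL^2$ solve $Q(P-u_0)\tilde f_a=0$, and let $\cM_{ab}=\la(P-u_0)\tilde f_b,e_a\ra$. These are holomorphic in $(z,\nu)$ and continuous in $b$, and
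\[
\ker(P-u_0)=\Big\{\sum x_a\tilde f_a:\ \cM x=0\Big\}.
\]
By \eqref{quasi} and Lemma \ref{resolvent}, $\|\tilde f_a-f_a\|\lesssim N^{s+2-M}$. Let $f_a^*=f_a(\bar k,\bar\mu)$. Since $(P-u_0)\tilde f_b$ is a combination of $e_1,e_2,e_3$,
\begin{align*}
\cM_{ab}&=\la(P-u_0)f_b,f_a^*\ra+\la\tilde f_b-f_b,Q(P-u_0)^*f_a^*\ra\\
&=\cM^0_{ab}-\la Zf_b,f_a^*\ra+O(N^{s+2-2M}).
\end{align*}
Thus $\cM=\cM^0+O(N^{-M})$, and for $a=1,2$,
\[
\cM_{a3}=-b_a+o(N^{-M}),\qquad\cM_{3a}=-\bar b_a+o(N^{-M}).
\]
As $\cM_{21}=-A(1+o(1))$, the second row of $\cM x=0$ determines
\[
x_1=-(\cM_{22}x_2+\cM_{23}x_3)/\cM_{21}.
\]
The first and third rows become a $2\times2$ system $S(x_2,x_3)^T=0$. With $h=-\det H/H_{21}$,
\begin{equation}\label{S}
S=\begin{pmatrix}h&0\\0&\ell\end{pmatrix}+O(N^{1-M}),\qquad
h=A\big(\nu^2-z^2-1+o(1)(1+|z|^2)\big).
\end{equation}
For bounded $z$ we have, more precisely,
\begin{equation}\label{Soff}
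S_{12}=-b_1-(\nu+z)b_2+o(N^{-M}),\qquad S_{21}=-\bar b_2-(\nu-z)\bar b_1+o(N^{-M}).
\end{equation}

\smallskip\noindent{\bf Step 2: the double point.}
By Rouch\'e's theorem, $h$ and $\ell$ have a common zero $(z^1,\nu^1)=(-3i/5,4/5)+o(1)$. The Jacobian matrix $\mathsf J$ of $(h,\ell)/A$ with respect to $(z,\nu)$ at this point is $\left(\begin{smallmatrix}6i/5&8/5\\0&1\end{smallmatrix}\right)+o(1)$. Let $\omega=(4+3i)/5$ and $d=(z-z^1,\nu-\nu^1)$. On the set $|d|\le N^{-M/2}$, $|b|\le N^{-M}$, the formulas \eqref{S} and \eqref{Soff} give
\begin{align*}
A^{-1}(S_{11},S_{22})^T&=\mathsf Jd+o(N^{-M/2}),\\
-(S_{12},\overline{S_{21}})&=(b_1+\bar\omega b_2,\ \bar\omega b_1+b_2)+o(N^{-M}).
\end{align*}
Both linear maps have bounded inverses, the second because $\bar\omega^2\ne1$. By Brouwer's fixed point theorem, $S=0$ at some point $(z_*,\nu_*,b)$ of this set. We fix this $b$. At $(z_*,\nu_*)$ the kernel of $P-u_0$ has dimension two. We let $\hi$ be its element with $(x_2,x_3)=(1,0)$. By \eqref{Hform},
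\begin{equation}\label{hiform}
\hi=\omega e_1+e_2+o_{L^2}(1).
\end{equation}

\smallskip\noindent{\bf Step 3: the low branch.}
From $S_{22}=0$ we get $|\nu_*-\nu_3(z_*)|\lesssim N^{1-M}/A$. For $z\in\cD$ and $|p|\le1$ substitute
\[
\nu=\nu_3(z)+\nu_*-\nu_3(z_*)+N^{-M/2}(z-z_*)p .
\]
This point lies in $\cT$, and $S$ vanishes at $z=z_*$. So $\tilde S=S/(z-z_*)$ is holomorphic in $(z,p)$. We claim that
\[
\frac{\tilde S_{11}}{A(z+z_*)}=-1+o(1),\quad
\tilde S_{22}=AN^{-M/2}(p+o(1)),\quad\tilde S_{12},\tilde S_{21}=O(N^{1-M}).
\]
For $|z-z_*|\ge1/10$ this follows from \eqref{S} and \eqref{lform}, since $|z^2-z_*^2|\gtrsim1+|z|^2$ there. For the other $z$ it then follows from the maximum principle. Note that $|z+z_*|\geq1/2$ on $\cD$.

By Rouch\'e's theorem, $\tilde S_{22}-\tilde S_{12}\tilde S_{21}/\tilde S_{11}$ has exactly one zero $p(z)$ in $|p|<1$, and it is holomorphic in $z$. This defines $\mu(z)$. Let $\lo(z)$ be the element of the kernel with $x_3=1$ and $x_2=-\tilde S_{12}/\tilde S_{11}$. Then $x_1,x_2=O(N^{s+2-M})$, so that $\lo=f_3+O_{L^2}(N^{s+2-M})$. We take for $f$ the function $f_3$ at $(z_*,\nu_*)$. Its frequencies are $O(N)$, and those which are not $O(1)$ have coefficients $O(A)$. Together with \eqref{quasi} and \eqref{tube} this proves (i). The function $\hi$ has $x_3=0$, so (ii) follows as well.

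\smallskip\noindent{\bf Step 4: the high branch.}
On $\cD'$ the function $1+z^2$ stays away from zero. By \eqref{Hform}, the equation $\det H=0$ has a holomorphic solution $\nu(z)=\sqrt{1+z^2}+o(1)$ there, with $\nu(\bar z_*)=4/5+o(1)$. Along this solution put
\[
\mu'=\mu^0+A\nu(z),\qquad g=f_2-(H_{22}/H_{21})f_1=(\nu-z)e_1+e_2+o_{L^2}(1).
\]
Then $\|(\mu'-L_k)g\|\lesssim N^{-M}$ by \eqref{quasi}. By \eqref{hiform}, $\la\hi,g(\bar z_*)\ra=\omega^2+1+o(1)$, and $\omega^2+1\neq0$. Finally $\Im\sqrt{1+z^2}>1/8$ at $z=(1+3i)/5$, which gives the arc in (iii).
\end{proof}

\section{The Growth Estimates}

Let $u$ be the solution of \eqref{ivp} with the data $u_0$ of Proposition \ref{node}. By Proposition \ref{apriori} and the local theory (recalled at the start of Section 6), it is global and smooth, and $\|u(t)\|_{E^s}\lesssim1$ uniformly in $t$ and $N$. We transport $\lo(z)$ and $\hi$ by Lemma \ref{transport}(b). Write $\lo(t)=\lo(t,z_*)$, and put
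\[
\kappa_*=|\Im k(z_*)|\sim A/N,\qquad T=\frac{M\log N}{AN}.
\]
At $z_*$, Proposition \ref{static} applies at all times with $K\sim N$.

\begin{lemma}[slow growth]\label{slow}
There is $d=d(s)\in(0,1/10]$ such that
\[
\log\|\lo(t)\|\le C/n+CN^{-d}ANt\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\vartheta=(s-1)/(s+1)$. For $z\in\cD$ we have $\kappa=A|\Im z|/N$. By \eqref{rate} and \eqref{st1}, the growth rate of $\lo(t,z)$ is at most
\[
C\kappa\big(n^2+\kappa^{-2/(s+1)}\big)\lesssim AN|\Im z|^\vartheta .
\]
Hence $\log\|\lo(t,z)\|\le C/n+CANt|\Im z|^\vartheta$ on $\cD$. By Lemma \ref{transport}, the left side is subharmonic in $z$. On the straight part of $\partial\cD$ we have $|\Im z|^\vartheta=N^{-\vartheta/10}$. On the circular part $|\Im z|^\vartheta\le N^{\vartheta/10}$. By comparison with a half-disc, the harmonic measure of the circular part at $z_*$ is $O(N^{-1/10})$. The lemma follows with $d=\min(\vartheta,1-\vartheta)/10$.
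\end{proof}

\begin{lemma}[fast growth]\label{fast}
There is an absolute constant $c_0>0$ such that $\|\hi(T)\|\ge N^{c_0M}$ for large $N$.
\end{lemma}

\begin{proof}
For $z\in\cD'$ we have $\Im k\sim A/N$, with absolute constants. Let $g(t,z)$ solve $g_t=B_kg$, $t\ge0$, with data $g(z)$. The function $r=(\mu'-L_k)g$ solves the same equation. Since $AT/N=o(1)$, \eqref{rate} shows that the propagator has norm at most $2$ on $[0,T]$. So $\|g(t,z)\|\lesssim1$ and $\|r(t,z)\|\lesssim N^{-M}$ on $[0,T]$.

Let $z$ lie on the arc where $|\Im\mu'|\ge A/10$. As long as $\|g\|\ge N^{-M/2}$, we have $\|r\|=o(A)\|g\|$. Then \eqref{impart} gives $\|\partial_xg\|\ge cN\|g\|$, with $c$ absolute. Since $\Re k=O(n)$, \eqref{rate} gives $\frac d{dt}\log\|g\|\le-c'AN$, with $c'$ absolute. Therefore
\[
\|g(T,z)\|\lesssim N^{-c'M}+N^{-M/2}
\]
on the arc. The function $\log\|g(T,z)\|$ is subharmonic on $\cD'$. The mean value inequality gives $\|g(T,\bar z_*)\|\lesssim N^{-2c_0M}$, with $c_0$ absolute.

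Finally, $\la\hi(t),g(t,\bar z_*)\ra$ is constant in time, because $B_k^*=-B_{\bar k}$. Its modulus is $\gtrsim1$, and the lemma follows.
\end{proof}

\begin{lemma}[choice of the time]\label{time}
There is $t_*\sim T$ such that $\|\lo(t_*)\|\lesssim N^{-c_0M/2}\|\hi(t_*)\|$, and such that $\phi_1=\hi(t_*)/\|\hi(t_*)\|$ and $\phi_2=\lo(t_*)/\|\lo(t_*)\|$ satisfy
\[
\|\partial_x\phi_1\|\gtrsim N,\qquad\|\partial_x\phi_2\|\lesssim N^{1-d/2}.
\]
\end{lemma}

\begin{proof}
Let $Y(t)=\log\|\hi(t)\|$. Then $Y(0)=O(1)$ and $Y(T)\ge c_0ANT$. By \eqref{rate} and \eqref{st1}, $Y'\lesssim AN$. Let $t_0$ be the last time in $[0,T]$ at which $Y=c_0ANT/2$. Then $t_0\gtrsim T$, and $\|\hi\|\ge N^{c_0M/2}$ on $[t_0,T]$. Moreover, the set of $t\in[t_0,T]$ where $Y'\ge c_0AN/4$ has measure $\gtrsim T$. On this set $\|D\hi\|\gtrsim N\|\hi\|$, by \eqref{rate}.

On the other hand, Lemma \ref{slow} and \eqref{rate} give $\|\lo\|\lesssim1$ on $[0,T]$, and
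\[
\int_0^T\frac{\|D\lo\|^2}{\|\lo\|^2}\,dt\lesssim N^{2-d}T .
\]
By Chebyshev's inequality, the integrand is $O(N^{2-d})$ at some point $t_*$ of the set above. Since $\Re k=O(n)$, we may replace $D$ by $\partial_x$ in both bounds.
\end{proof}

\begin{lemma}[bilinear lower bound]\label{bilinear}
There is $c>0$, independent of $N$, such that the projection $\Pi$ on the frequencies $\{|\xi|\ge cN,\ |\eta|\ge cN^2\}$ satisfies $\|\Pi(\phi_1\bar\phi_2)\|\gtrsim1$.
\end{lemma}

\begin{proof}
By \eqref{st1}, $\|\partial_x^2\phi_1\|\lesssim N^2$ and $\|m\phi_j\|\lesssim1$. Since $\|\partial_x\phi_1\|\gtrsim N$, we have $\|1_{|\xi|\ge c_1N}\phi_1\|\gtrsim1$ for some $c_1>0$. Define
\[
\phi_1'=1_{m\le N^{1/2}}\,\phi_1,\qquad\psi_1=1_{|\xi|\ge c_1N}\,\phi_1',\qquad
\psi_2=1_{m\le N^{1/2}}1_{|\xi|\le N^{1-d/4}}\,\phi_2 .
\]
Then $\|\psi_1\|\gtrsim1$, and all these functions are bounded in $L^4$ by \eqref{L4}. The differences $\phi_1-\phi_1'$ and $\phi_2-\psi_2$ are $o(1)$ in $L^2$. By interpolation they are $o(1)$ in $X$, and hence in $L^4$. On the Fourier supports of $\phi_1',\psi_1,\psi_2$ we have
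\begin{equation}\label{parabola}
\eta=-\xi(2\theta+\xi)+O(N^{1/2}),\qquad\theta=O(n).
\end{equation}
So $\psi_1\bar\psi_2$ is in the range of $\Pi$ for small $c$, and it is bounded in $L^2$. Moreover
\[
\la\phi_1\bar\phi_2,\psi_1\bar\psi_2\ra=\int\phi_1'\bar\psi_1|\psi_2|^2+o(1).
\]
By \eqref{parabola}, a frequency of $|\psi_2|^2$ with $\xi\neq0$ has $|\xi|=o(N)$ and $|\eta|=o(N|\xi|)$. A frequency of $\phi_1'\bar\psi_1$ with $0<|\xi|=o(N)$ has $|\eta|\gtrsim N|\xi|$. Hence only $\xi=0$ contributes, and the integral equals $\int[|\psi_1|^2]_x[|\psi_2|^2]_x$. By \eqref{st2}, $[|\psi_2|^2]_x=1+o(1)$ in $L^2$. So the integral is $\|\psi_1\|^2+o(1)\gtrsim1$.
\end{proof}

\section{Proof of Theorem \ref{bounded}, Theorem \ref{generic} and Theorem \ref{instab}}

\begin{proof}[Proof of Theorem \ref{bounded}]
We use the classical local theory \cite{IN}. The IVP \eqref{ivp} is locally well-posed in $H^r$ for $r>2$, and the solution continues in $H^r$ as long as $\int\|\nabla u\|_{L^\infty}dt$ is finite. This is proved by the energy method, in which the skew-adjoint linear part plays no role, so it holds for every $\gamma$.

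For smooth data, Proposition \ref{apriori} with $s=4$ bounds $\|\nabla u\|_{L^\infty}$. So the solution is global and smooth, and \eqref{unif} holds. For $u_0\in H^s$ with $s>7/2$, approximation by smooth data gives \eqref{unif} on the interval of existence. This again bounds $\|\nabla u\|_{L^\infty}$, so the solution is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
We keep the notation of Section 5. By Lemma \ref{bilinear} and polarization, there is $j\in\{0,1,2,3\}$ such that $\|\Pi|\phi_2+i^j\phi_1|^2\|\gtrsim1$. By Lemma \ref{time}, $\phi_2+i^j\phi_1$ is a multiple of $\phi(t_*)$, where
\[
\phi(t)=\lo(t)+\delta\hi(t),\qquad|\delta|\lesssim N^{-c_0M/2}.
\]
Let $F$ be associated to $\phi$ as in Lemma \ref{darboux}. The function $2\kappa_*F$ is the convolution in $x$ of $|\phi|^2$ with a periodic probability density equal to $(2\pi)^{-1}(1+O(\kappa_*))$. By \eqref{st2},
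\begin{equation}\label{Fsize}
2\kappa_*F=\|\phi(t)\|^2(1+O(\kappa_*N))
\end{equation}
uniformly in $(x,y,t)$. In particular $F>0$, and $\tilde u=u+2\partial_x^2\log F$ is a smooth solution of \eqref{ivp}.

\smallskip\noindent{\bf The time $t=0$.}
At the double point, $|\zeta|^{1/2}\lesssim N\kappa_*^{-1}(1+|P|)$. Also $\|u_0\|_{C^r}\lesssim N^{2r}$. Iterating $P\phi=u_0\phi$ gives $\|\phi(0)\|_{H^{2s+2}}\lesssim N^{C(s)}$, with an exponent that does not depend on $M$. The function $f$ of Proposition \ref{node} satisfies the same bound, and
\[
\|\phi(0)-f\|\lesssim N^{s+2-M}+N^{-c_0M/2}.
\]
We now fix $M=M(s)$ so large that, by interpolation, $\|\phi(0)-f\|_{H^{s+1}}=o(1)$. Then $|\phi(0)|^2$ is $1+o(1)$ in $L^\infty$ and $O(N)$ in $H^{s+1}$. The same is true of $2\kappa_*F$, which is an average of translates of $|\phi(0)|^2$. By \eqref{incr} and Moser's estimate for compositions,
\[
\|\tilde u(0)-u_0\|_{H^s}\lesssim\kappa_*\Big\|\frac{|\phi(0)|^2}{2\kappa_*F}\Big\|_{H^{s+1}}\lesssim\kappa_*N=o(1).
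\]
So both $u(0)$ and $\tilde u(0)$ are within $C_{s,\gamma}\eps$ of $U$ in $H^s$.

\smallskip\noindent{\bf The time $t=t_*$.}
Let $\rho=|\phi(t_*)|^2/\|\phi(t_*)\|^2$. We have $\|\rho\|\lesssim1$ by \eqref{L4} and \eqref{st1}. We have $\|\Pi\rho\|\gtrsim1$ because $\|\phi_2+i^j\phi_1\|\le2$. By \eqref{incr} and \eqref{Fsize},
\[
\partial_x^{-1}(\tilde u-u)(t_*)=4\kappa_*(\rho-1)+O_{L^2}(\kappa_*^2N).
\]
Therefore $\|\Pi(\tilde u-u)(t_*)\|\gtrsim\kappa_*N\sim N^{-s}$. So one of the two solutions $u,\tilde u$, which we call $v$, satisfies $\|\Pi v(t_*)\|\gtrsim N^{-s}$. Since $|\zeta|\gtrsim N^2$ on the range of $\Pi$, we get $\|v(t_*)\|_{H^\sigma}\gtrsim N^{2\sigma-s}$. Finally $t_*\sim T\sim N^{s-1}\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For $s/2<\sigma\le s$, $0\le\alpha<(2\sigma-s)/(s-1)$ and $j\in\mathbb N$, let
\[
\mathcal O_{\sigma,\alpha,j}=\{u_0\in H^s:\ \|u(t)\|_{H^\sigma}>jt^\alpha\text{ for some }t>j\}.
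\]
This set is open, by Theorem \ref{bounded}. It is dense by Theorem \ref{instab}, because the admissible polynomials $U$ are dense in $H^s$, $\eps$ is arbitrary, and
\[
N^{2\sigma-s}(N^{s-1}\log N)^{-\alpha}\to\infty\qquad\text{as }N\to\infty .
\]
By Baire's theorem, the intersection of these sets over all rational $\sigma,\alpha$ and all $j$ is a dense $G_\delta$ set. Its elements have the required growth as $t\to+\infty$, for rational $\sigma,\alpha$ and then, by monotonicity, for all $\sigma,\alpha$. The equation is invariant under $(x,t)\mapsto(-x,-t)$. Intersecting this set with its image under $x\mapsto-x$ gives the growth in both directions of time.
\end{proof}

\end{document}
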